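# A free boundary problem for $L^p$-solvability of parabolic Dirichlet problems with coefficients that are only measurable in space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Omega$ be the region above a Lip(1,1/2) graph, and let $\mathcal L=\partial_t-\operatorname{div}A\nabla$. We prove that if the $L^p$ Dirichlet problem is solvable for $\mathcal L$ and $\mathcal L^*$, then the graph is parabolic uniformly rectifiable, for every symmetric elliptic matrix $A=A(X)$ that is merely bounded and measurable. Dependence on time is allowed under a square Carleson condition, which also covers all Dahlberg–Kenig–Pipher matrices. For non-symmetric measurable $A(X)$, the same conclusion follows from solvability on both sides of the graph.

## 1. Introduction

We study the operators
$$\mathcal L=\partial_t-\operatorname{div}A\nabla,\qquad \mathcal L^*=-\partial_t-\operatorname{div}A^*\nabla$$
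in $\mathbb R^{n+1}$, $n\ge2$, where $A=A(X,t)$ is a real measurable matrix with
$$|A|\le\Lambda,\qquad A\eta\cdot\eta\ge\Lambda^{-1}|\eta|^2\quad(\eta\in\mathbb R^n).\tag{1.1}$$
Bortz, Ferris, Hidalgo-Palencia and Hofmann [BFHH] proved that $L^p$ solvability above a Lip(1,1/2) graph forces the graph to be parabolic uniformly rectifiable, provided $\nabla A$ and $\partial_tA$ satisfy an $L^1$ Carleson condition. They asked whether the $L^2$ (Dahlberg–Kenig–Pipher) condition is enough. We show that, for the pair $\mathcal L,\mathcal L^*$, it is enough, and that a symmetric matrix needs no regularity in space at all.

**Theorem 1.1.** *Let $\Omega$ be the region above the graph of a Lip(1,1/2) function $\psi$. Let $A$ satisfy (1.1) and the Carleson condition in time of Definition 4.2. This includes:*

*(i) every symmetric, time-independent, measurable matrix;*

*(ii) every matrix, symmetric or not, that satisfies the $L^2$ Carleson condition.*

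*If the $L^p$ Dirichlet problem is solvable for $\mathcal L$ and $\mathcal L^*$ for some $p<\infty$, then $D_t^{1/2}\psi\in\mathrm{BMO}$, with a bound depending only on the constants in the hypotheses. Equivalently, $\partial\Omega$ is parabolic uniformly rectifiable.*

**Theorem 1.2.** *Let $\Omega$ be as above, and let $A=A(X)$ be any time-independent measurable matrix satisfying (1.1), not necessarily symmetric. If the $L^p$ Dirichlet problem for $\mathcal L$ is solvable in both $\Omega$ and $\mathbb R^{n+1}\setminus\overline\Omega$ for some $p<\infty$, then the same conclusion holds.*

In case (ii) the converse of Theorem 1.1 is known (see the introduction of [BFHH]), so there we obtain an equivalence. In case (i) the converse fails already in a half-space, because elliptic measure can be singular [CFK].

The problem goes back to Hunt's conjecture that caloric measure is absolutely continuous on every Lip(1,1/2) graph, which Kaufman and Wu [KW] disproved. Lewis and Murray [LM] showed that $D_t^{1/2}\psi\in\mathrm{BMO}$ suffices for $L^p$ solvability of the heat equation. Bortz, Hofmann, Martell and Nyström [BHMN1] showed that it is necessary. For the heat equation, necessity has since been extended beyond graphs [BHMN2], to Carleson measure estimates [BHHW], and to qualitative absolute continuity [BEFS].

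To our knowledge, all earlier necessity results require regularity of the coefficients in space. The elliptic theory suggests that this is unavoidable, since rough coefficients can make elliptic measure comparable to length on a purely unrectifiable set [DM]. Our theorems show that regularity of the boundary *in time* behaves differently. A stationary medium, however rough, cannot compensate for irregular motion of the boundary.

The arguments of [BHMN1, BFHH] estimate second derivatives of the Green function and parametrize its level sets. Neither is available here, and the only symmetry left is translation in time. We prove an inequality at a single scale (Proposition 5.2) by a blow-up argument, and then sum it. The blow-up requires two Liouville theorems.

The first is nonlinear. A Green function with constant Poisson kernel solves an equation of the type found in the dam problem, and we adapt the $L^1$ contraction property of that problem (cf. [Ca]). The second is linear. It says that a forward and a backward solution with the same Cauchy data are stationary.

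Several auxiliary ideas are borrowed. Compactness was used for the elliptic free boundary problem in [HMMTZ]. The square function of an $A_\infty$ weight comes from [FKP], and oscillation over Carleson boxes from [DLM]. The iteration on time derivatives follows the pattern of [CM]. Subtracting the Green functions of the two sides is the usual device in two-phase problems; see [N2].

**Remark 1.3.** Theorem 1.1 contains the non-symmetric theorem of [BFHH]. For symmetric matrices satisfying their $L^1$ condition, those authors need solvability for $\mathcal L$ only, and we do not recover that statement. We do not know whether the hypothesis on $\mathcal L^*$ can be dropped for measurable coefficients.

## 2. Preliminaries

### 2.1. Notation

- We write $\mathbf X=(X,t)=(x_0,x,t)\in\mathbb R\times\mathbb R^{n-1}\times\mathbb R$ and $\mathbf x=(x,t)$. Distances and Hölder norms are parabolic, and $\nabla$ is the spatial gradient.
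- $Q_r(\mathbf x)=\{(y,s):|y_i-x_i|<r,\ |s-t|<r^2\}$ has size $\ell(Q_r(\mathbf x))=r$, and $Q_r=Q_r(0)$. Also $B_R=(-R,R)^n$, $T_R=B_R\times(-R^2,R^2)$ and $D=\{X:x_0>0\}$.
- $M=2+\|\psi\|_{\mathrm{Lip}(1,1/2)}$, $\Psi(\mathbf x)=(\psi(\mathbf x),\mathbf x)$ and $\delta(\mathbf X)=x_0-\psi(\mathbf x)$. Thus $\Omega=\{\delta>0\}$ and $\Sigma=\partial\Omega=\{\delta=0\}$. The *lift* of a measure on $\mathbb R^n$ is its image under $\Psi$.
- $T(\mathbf x,r)=\{|y_0-\psi(\mathbf x)|<4nMr\}\times Q_r(\mathbf x)$. Note that $T(\mathbf x,r)\subset T(\mathbf y,4r)$ for $\mathbf y\in Q_r(\mathbf x)$.
- $\langle g\rangle_E$ is the mean of $g$ over $E$. For a box $T=B\times I$, $\langle\!\langle g\rangle\!\rangle_T$ is the mean of $g(X,t,t')$ over $B\times I\times I$.
- $y^h(X,t)=y(X,t+h)$, and likewise for functions and measures on $\mathbb R^n$.

### 2.2. Regular Lip(1,1/2) graphs

Scales in sums and suprema are powers of 2. Put
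$$\beta(\mathbf x,r)=\inf_\pi r^{-1}\langle|\psi-\pi|^2\rangle_{Q_r(\mathbf x)}^{1/2},\qquad \|g\|_{\mathcal C}^2=\sup_{\mathbf x,R}\sum_{r\le R}\langle g(\cdot,r)^2\rangle_{Q_R(\mathbf x)},$$
where $\pi$ runs over affine functions of $x$ alone. The conditions $\|\beta\|_{\mathcal C}<\infty$ and $D_t^{1/2}\psi\in\mathrm{BMO}$ are quantitatively equivalent, and they characterize parabolic uniform rectifiability of $\Sigma$; see [HLN] and [BFHH, §2].

### 2.3. Weak calculus and G-convergence

Let $y,z$ be continuous with gradients in $L^2_{loc}$. Suppose that $\mathcal Ly=\lambda+\operatorname{div}F$ and $\mathcal L^*z=\lambda'+\operatorname{div}F'$, where $\lambda,\lambda'$ are Radon measures and $F,F'\in L^2_{loc}$. Mollifying in space-time justifies the product and chain rules. Thus, for $\zeta\in C_c^\infty$,
$$\int\!\big[-yz\zeta_t+(zA\nabla y-yA^*\nabla z)\cdot\nabla\zeta\big]=\int z\zeta\,d\lambda-\int y\zeta\,d\lambda'-\int F\cdot\nabla(z\zeta)+\int F'\cdot\nabla(y\zeta).\tag{2.1}$$
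When $F=0$ we also have Kato's inequality $\mathcal L|y|\le|\lambda|$.

**Lemma 2.1.** *Let $S_j(X)$ be symmetric and uniformly elliptic. Along a subsequence there is a symmetric elliptic $S(X)$ with the following properties, for every box $B\times I$.*

*(a) If $y_j\rightharpoonup y$ in $H^1(B)$ and $\operatorname{div}S_j\nabla y_j$ is precompact in $H^{-1}(B)$, then $S_j\nabla y_j\rightharpoonup S\nabla y$ in $L^2(B)$.*

*(b) Suppose $\pm\partial_ty_j-\operatorname{div}S_j\nabla y_j=g_j+\operatorname{div}F_j$ weakly in $B\times I$, with $y_j,g_j$ bounded and $F_j\to0$ in $L^2$. Then, along a subsequence, $y_j\to y$ and $S_j\nabla y_j\rightharpoonup S\nabla y$ in $L^2_{loc}$.*

Part (a) is the compactness theorem for G-convergence [MT]. For (b), use Caccioppoli's inequality and the Aubin–Lions lemma, and apply (a) to $\int y_j\chi(t)\,dt$ for $\chi\in C_c^\infty(I)$.

### 2.4. Convention concerning constants

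Implicit constants depend only on $n,\Lambda,M$. Further dependence is shown by subscripts.

## 3. Boundary estimates in Lip(1,1/2) domains

### 3.1. PDE estimates

We use the estimates of De Giorgi, Nash, Moser and Aronson, the inequalities of Caccioppoli and Hardy, and Hölder continuity at the boundary; see [A, Li]. In particular, the solution of a Dirichlet problem in a box, with zero data and right side $\operatorname{div}\mathbf g$, has Hölder norm at most $C\|\mathbf g\|_\infty$.

We also use two forms of the boundary Harnack principle.

- The quotient of two positive parabolic solutions vanishing on a surface box is bounded below, in a smaller box, by a multiple of the quotient of their values at corkscrew points [FGS, N1].
- Let $U$ and $y$ solve a symmetric elliptic equation in a half-cube and vanish on its flat face, with $U>0$. Then $y/U$ is Hölder continuous in the concentric half-cube of half the size, with scale-invariant bounds [K, §1.3].

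Fix $\gamma\in(0,1/2)$ smaller than all these Hölder exponents, also after any shear $x_0\mapsto x_0-\mathbf a\cdot x$ with $|\mathbf a|\le M$. Put $\kappa=\gamma/4$.

### 3.2. Green functions with pole at infinity

Fix $\varphi\in C_c^\infty(Q_1)$ with $\varphi\ge0$, $\varphi(0)>0$ and $\int\varphi=1$. Let $\varphi_r$ be its parabolic dilate of integral one.

**Lemma 3.1.** *There are continuous functions $u,v\ge0$, positive exactly in $\Omega$, and doubling measures $\nu_u,\nu_v$ on $\mathbb R^n$ with lifts $\mu_u,\mu_v$, such that*
$$\mathcal Lu=-\mu_u,\qquad\mathcal L^*v=-\mu_v\quad\text{in }\mathbb R^{n+1}.$$
*With $\Theta_u(\mathbf x,r)=\varphi_r*\nu_u(\mathbf x)$, we have*
$$u(\mathbf X)\approx\delta(\mathbf X)\,\Theta_u(\mathbf x,\delta(\mathbf X))\quad\text{in }\Omega,\tag{3.1}$$
$$\sup_{T(\mathbf x,r)}u+r^\gamma[u]_{C^\gamma(T(\mathbf x,r))}+r\langle|\nabla u|^2\rangle^{1/2}_{T(\mathbf x,r)}\lesssim r\,\Theta_u(\mathbf x,r).\tag{3.2}$$
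*The same estimates hold for $v$.*

*Proof.* Take Green functions whose poles are the forward (respectively backward) corkscrew points for the surface boxes over $Q_k$. Normalize them so that the associated parabolic measure gives $\Psi(Q_1)$ mass one. The Carleson estimate, the backward Harnack inequality, the comparison of Green function and parabolic measure, and doubling are collected in [BFHH, §3], following [FSY, N1]. They give doubling, (3.1) and (3.2) uniformly over $Q_{ck}$. Let $k\to\infty$ along a subsequence. ∎

### 3.3. Time-independent coefficients

**Lemma 3.2.** *If $A=A(X)$, and $\mathcal Ly=0$ or $\mathcal L^*y=0$ in $T_R$, then*
$$\sup_{T_{R/4}}|\partial_ty|\lesssim R^{-2}\langle\!\langle|y(X,t)-y(X,t')|\rangle\!\rangle_{T_R}.$$

*Proof.* Take $R=1$. Time differences of solutions are solutions. Applying the Hölder estimate finitely many times to fractional difference quotients [CC, Lemma 5.6] bounds the time derivative of a solution locally by its $L^1$ norm. Apply this, and local boundedness, to $y^h-y$ in the identity
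$$\partial_ty=-\int\chi(h)\,\partial_t(y^h-y)\,dh-\int\chi'(h)(y^h-y)\,dh,$$
where $\chi\in C_c^\infty(-\frac18,\frac18)$ and $\int\chi=1$. ∎

**Lemma 3.3.** *Let $\mathcal A=\operatorname{div}S(X)\nabla$ with $S$ symmetric and elliptic. Suppose that $U\approx(x_0)_+$ and $\mathcal AU=\mathcal H^{n-1}|_{\partial D}$. Let $Z\in H^1_{loc}(\mathbb R^n)$ vanish outside $D$ and solve $\mathcal AZ=\sigma\in L^\infty_{loc}$ in all of $\mathbb R^n$.*

*(a) Locally, $|Z|\le Cx_0^{1+\gamma/2}$ in $D$, with $C$ controlled by local bounds for $Z$ and $\sigma$.*

*(b) If $\sigma=0$ and $\sup_{B_R}|Z|=O(R^{1+\kappa})$, then $Z=0$.*

*Proof.* Center all cubes at a point of $\partial D$, and put $N(r)=r^{-1}\sup_{B_r}|Z|$. Let $r\le R/4$. In $B_R\cap D$, subtract from $Z$ the $H^1_0$ solution with right side $\sigma$, which is $O(R^2\sup_{B_R}|\sigma|)$. Hölder continuity of quotients then gives $c_0\in\mathbb R$ with
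$$\sup_{B_{2r}}|Z-c_0U|\lesssim\mathcal E:=r(r/R)^\gamma N(R)+R^2\sup_{B_R}|\sigma|.$$
The boundary Caccioppoli inequality gives $\langle|\nabla(Z-c_0U)|^2\rangle_{B_r}^{1/2}\lesssim\mathcal E/r$. Testing $\mathcal A(Z-c_0U)=\sigma-c_0\mathcal H^{n-1}|_{\partial D}$ with a cutoff for $B_r$ yields $|c_0|r\lesssim\mathcal E$. Hence $N(r)\lesssim\mathcal E/r$. Iterating with a small fixed ratio $r/R$ gives (a), and letting $R\to\infty$ gives (b). ∎

## 4. The assumptions in Theorems 1.1 and 1.2

**Definition 4.1.** The $L^p$ Dirichlet problem is *solvable* if the solution $y$ given by parabolic measure satisfies $\|N_*y\|_{L^p(\Sigma)}\le C\|f\|_{L^p(\Sigma)}$, where $f$ is the datum and $N_*$ is the non-tangential maximal function.

Solvability for some $p<\infty$ is equivalent to a uniform reverse Hölder inequality for parabolic measure [BFHH, §4]. That inequality passes to the limit in Lemma 3.1. So solvability for $\mathcal L$ gives $\nu_v\in A_\infty$, and solvability for $\mathcal L^*$ gives $\nu_u\in A_\infty$. We use $A_\infty$ in the equivalent form
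$$d\nu=k\,d\mathbf x,\qquad[\nu]:=\sup_Q\langle k\rangle_Q\exp\big(-\langle\log k\rangle_Q\big)<\infty.$$

**Definition 4.2.** Call $\bar A$ *stationary* if it is measurable, independent of $t$, satisfies (1.1), and has constant antisymmetric part. For $\mathbf Y\in\Omega$, let $\operatorname{dev}_{\bar A}(\mathbf Y)$ be the essential supremum of $|A-\bar A|$ over the ball of center $\mathbf Y$ and radius $\operatorname{dist}(\mathbf Y,\Sigma)/2$. If $\delta|\nabla A|+\delta^2|\partial_tA|\le\Lambda$ in $\Omega$, we allow $\operatorname{dev}_{\bar A}=|A-\bar A|$ instead. Set
$$\alpha(\mathbf x,r)=\inf_{\bar A\text{ stationary}}\big\langle(\operatorname{dev}_{\bar A})^2\big\rangle_{T(\mathbf x,r)\cap\Omega}^{1/2}.$$
We say that $A$ satisfies the *Carleson condition in time* if $\|\alpha\|_{\mathcal C}<\infty$.

In case (i) of Theorem 1.1 we have $\alpha=0$.

For case (ii), let $o(W)$ be the oscillation of $A$ on a slightly dilated Whitney cube $W$. For $A$ satisfying the pointwise derivative bounds, one may instead let $o(W)$ be the $L^2$ mean there of $\delta|\nabla A|+\delta^2|\partial_tA|$. The $L^2$ Carleson condition says that
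$$\sum_{W\subset T(\mathbf x,R)}o(W)^2\ell(W)^{n+1}\lesssim R^{n+1},$$
and the condition of [BFHH] implies it. Let $\bar A$ be the mean of $A$ on a Whitney cube at the top of $T(\mathbf x,r)$. Chaining vertically, and using Poincaré's inequality and Hardy's inequality $\int_0^r(\int_s^rg\,\frac{ds'}{s'})^2ds\le4\int_0^rg^2$, we get
$$\alpha(\mathbf x,r)^2\lesssim r^{-n-2}\sum_{W\subset T(\mathbf x,Cr)}o(W)^2|W|.$$
Summing in $r$ gives $\|\alpha\|_{\mathcal C}<\infty$. The same argument covers products $a(X)B(X,t)$, where $a\approx1$ is measurable and $B$ is symmetric and of type (ii).

## 5. Step 1: Reduction to an inequality at a single scale

By the one-third trick, there are $2^n$ dyadic grids of half-open parabolic cubes such that every $Q_R(\mathbf x)$ lies in a grid cube of size at most $CR$. For a doubling measure $\nu$, write $\nu_P=\nu(P)/|P|$ and define
$$\epsilon_\nu(\mathbf x,r)=\sum_P\max_{P'}\Big|\log\frac{\nu_{P'}}{\nu_P}\Big|,\qquad\epsilon_\psi(\mathbf x,r)=\sum_P\max_{P'}\big|\langle\nabla\psi\rangle_{P'}-\langle\nabla\psi\rangle_P\big|.$$
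Here $P$ runs over the grid cubes of size $r$ containing $\mathbf x$, and $P'$ runs over the children of $P$.

**Lemma 5.1.** *We have $\|\epsilon_\nu\|^2_{\mathcal C}\lesssim\log[\nu]$ and $\|\epsilon_\psi\|_{\mathcal C}\lesssim\|\nabla\psi\|_{\mathrm{BMO}}\lesssim M$.*

*Proof.* The second bound is orthogonality of martingale differences. For the first, the ratios $\varrho=\nu_{P'}/\nu_P$ have mean one over the children of $P$, and they are comparable to one. Since $(\log\varrho)^2\lesssim\varrho-1-\log\varrho$,
$$|P|\max_{P'}(\log\varrho)^2\lesssim|P|\log\nu_P-\sum_{P'}|P'|\log\nu_{P'}.$$
Sum over the subcubes of a grid cube $P_0$. The right side telescopes, and Jensen's inequality bounds the total by $|P_0|\log[\nu]$. ∎

The next quantity measures both the time oscillation of $u$ and $v$ and their difference:
$$\xi(\mathbf x,r)=\frac1r\Big\langle\!\!\Big\langle\Big|\frac{u(Y,s)}{\Theta_u(\mathbf x,r)}-\frac{v(Y,s')}{\Theta_v(\mathbf x,r)}\Big|^2\Big\rangle\!\!\Big\rangle_{T(\mathbf x,r)}^{1/2}.$$
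Set
$$b=\beta+\xi,\qquad e=\epsilon_{\nu_u}+\epsilon_{\nu_v}+\epsilon_\psi+\alpha.$$
By (3.2), $b\lesssim1$. For a function $g(\mathbf x,r)$, define
$$g^*(\mathbf x,r)=\sup_{R\ge r,\ s\le R}\Big(\frac{rs}{R^2}\Big)^\kappa\langle g(\cdot,s)^2\rangle^{1/2}_{Q_R(\mathbf x)}.$$

**Proposition 5.2.** *For every $\theta>0$ there is $C_\theta$ such that $b\le\theta b^*+C_\theta e^*$ at every $(\mathbf x,r)$.*

*Proof of Theorem 1.1, assuming Proposition 5.2.* Let
$$N_m=\sup_{\mathbf x,R}\sum_{i=0}^m\langle b(\cdot,2^{-i}R)^2\rangle_{Q_R(\mathbf x)},$$
which is finite. Subdividing cubes shows that $N_{m+l}\le(1+l)N_m$. By definition,
$$b^*(\mathbf y,r)^2\le\sum_{k,l\ge0}2^{-2\kappa(k+l)}\langle b(\cdot,2^{k-l}r)^2\rangle_{Q_{2^kr}(\mathbf y)}.$$
Put $r=2^{-i}R$, average over $\mathbf y\in Q_R(\mathbf x)$, and sum over $0\le i\le m$. For fixed $k,l$, the terms with $i\ge k$ contribute at most $CN_{m+l+1}$, by Fubini. Each term with $i<k$ is at most $N_l$. So the total is at most $CN_m$.

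The same computation bounds the corresponding sum for $e^*$ by $C\|e\|^2_{\mathcal C}$. Hence $N_m\le C\theta^2N_m+C_\theta\|e\|_{\mathcal C}^2$. Choose $\theta$ small, let $m\to\infty$, and use Lemma 5.1:
$$\|\beta\|_{\mathcal C}^2\lesssim\log[\nu_u]+\log[\nu_v]+\|\nabla\psi\|_{\mathrm{BMO}}^2+\|\alpha\|_{\mathcal C}^2.\qquad∎$$

## 6. Step 2: Setting up the blow-up

Suppose that Proposition 5.2 fails for some $\theta$. After translating and dilating, there are $A_j,\psi_j,u_j,v_j$, with the same structural constants and with $\psi_j(0)=0$, such that $b_j>\theta b_j^*+je_j^*$ at $(0,1)$. Normalize $\Theta_{u_j}(0,1)=\Theta_{v_j}(0,1)=1$, and put $d_j=b_j(0,1)+b_j^*(0,1)$.

We pass to subsequences freely and usually omit $j$. The symbol $o(\cdot)$ refers to $j\to\infty$, with all other parameters fixed. We have $0<d\lesssim1$ and
$$b(0,1)\ge\tfrac{\theta}{1+\theta}\,d.\tag{6.1}$$
For $R\ge1$ and $s\le R$ we also have
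$$\langle b(\cdot,s)^2\rangle_{Q_R}^{1/2}\le R^{2\kappa}s^{-\kappa}d,\qquad\langle e(\cdot,s)^2\rangle_{Q_R}^{1/2}\le R^{2\kappa}s^{-\kappa}d/j.\tag{6.2}$$
We will contradict (6.1) by proving that $b(0,1)=o(d)$.

**Lemma 6.1.** *Fix $R\ge1$.*

*(a) Uniformly for $g$ in the unit ball of $C^\gamma$ and supported in $Q_R$,*
$$\int g\,d\nu_u=\int g+o(d),\qquad\int g\,d\nu_v=\int g+o(d),\qquad\int g\,(\nabla\psi-\mathbf a_j)=o(d),$$
*where $\mathbf a_j=\int\varphi\nabla\psi$.*

*(b) There is a family $\mathcal B$ of cubes with $\sum_{\mathcal B}\ell(P)|P|=o(d^2)$ that has the following property. Let $E(\mathbf x)=\sup_{P\in\mathcal B}(2\ell(P)-\operatorname{dist}(\mathbf x,P))_+$. For large $j$,*
$$c(\delta-E)\le u,v\le C(\delta_++E)\quad\text{in }T(0,R),$$
*with $c,C$ independent of $R$.*

*Proof.* Take a grid cube $P_0\supset Q_{4R}$ of size comparable to $R$. Let $\mathcal B$ consist of its maximal dyadic subcubes $P$ for which $|\log(\nu_P/\nu_{P_0})|>1$ for $\nu=\nu_u$ or $\nu=\nu_v$. On such a cube of size $s$, we have $\sum_{s<s'\le\ell(P_0)}e(\cdot,s')>1$. By Chebyshev's inequality and (6.2), these cubes have total measure at most $C_Rs^{-2\kappa}(d/j)^2$. Since $\gamma>2\kappa$,
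$$\sum_{\mathcal B}\ell(P)^\gamma|P|=o(d^2).$$
The same then holds with exponent 1 in place of $\gamma$.

By doubling, $\nu_P\approx\nu_{P_0}\le C_R$ for all $P\subset P_0$ not strictly contained in a cube of $\mathcal B$. Expand $\nu$ in martingale differences, stopping at $\mathcal B$. This gives
$$\Big|\int g\,d\nu-\nu_{P_0}\int g\Big|\le C_R\sum_{s\le\ell(P_0)}s^\gamma\int_{P_0}e(\cdot,s)+C_R\sum_{\mathcal B}\ell(P)^\gamma|P|=o(d).$$
Testing with $\varphi$ shows that $\nu_{P_0}=1+o(d)$. The expansion of $\nabla\psi$ is handled in the same way, without stopping. This proves (a).

For (b), we now know that $\Theta_u(\mathbf x,r)\approx\Theta_v(\mathbf x,r)\approx1$ when $\mathbf x\in Q_R$ and $E(\mathbf x)\le r\lesssim R$. Apply (3.1) where $\delta\ge E$, and apply (3.2) with $r=E(\mathbf x)$ elsewhere. ∎

Note that $\|E\|_{L^1}=o(d^2)$ and $\|E\|_{L^2}=o(d)$. We will use Lemma 6.1 with large multiples of $R$ without comment.

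**Lemma 6.2.** *There are symmetric elliptic matrices $S_j(X)$ such that, with $\mathcal A_j=\operatorname{div}S_j\nabla$,*
$$(\partial_t-\mathcal A_j)u=-\mu_u+\operatorname{div}F_u,\qquad(-\partial_t-\mathcal A_j)v=-\mu_v+\operatorname{div}F_v,\tag{6.3}$$
*and $\|F_u\|_{L^2(T_R)}+\|F_v\|_{L^2(T_R)}=o(d)$ for every $R$.*

*Proof.* By (6.2), $\alpha(0,R)\lesssim R^\kappa d/j$. So if $R_j\to\infty$ slowly enough, there are stationary $\bar A_j$ with $\int_{T(0,R_j)\cap\Omega}(\operatorname{dev}_{\bar A_j})^2=o(d^2)$. Let $S_j$ be the symmetric part of $\bar A_j$. A constant antisymmetric matrix contributes nothing to the equation. Hence (6.3) holds with $F_u=(A-\bar A_j)\nabla u$ and $F_v=(A-\bar A_j)^*\nabla v$.

On Whitney cubes meeting $\{\delta\ge E\}$, the mean of $|\nabla u|^2$ is bounded, by (3.1) and Caccioppoli's inequality. Under the second option in Definition 4.2, $\nabla u$ is bounded there pointwise, by interior regularity. These cubes contribute $o(d^2)$ to $\int|F_u|^2$. The region $\{0<\delta<E\}$ is covered by boxes of size $C\ell(P)$ over the cubes $P\in\mathcal B$. By (3.2), it contributes at most $C\sum\ell(P)|P|=o(d^2)$. The same applies to $v$. ∎

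**Lemma 6.3.** *Let $\pi$ be the minimizer for $\beta(0,1)$, and let $\hat\psi=(\psi-\pi)/d$. For $s\le R$,*
$$\int_{Q_R}\big\langle|\hat\psi-\hat\psi(\mathbf x)|^2\big\rangle_{Q_s(\mathbf x)}\,d\mathbf x\le C_Rs^{2-2\kappa}.\tag{6.4}$$
*Along a subsequence, $\hat\psi$ converges in $L^2_{loc}$ to the sum of an affine function of $x$ and a function $\dot\psi(t)$.*

*Proof.* The minimizers for $\beta(\mathbf x,s)$ and $\beta(\mathbf x,2s)$ differ on $Q_s(\mathbf x)$ by at most $Cs\beta(\mathbf x,2s)$. Telescope their values at $x$ toward scale zero, and their slopes toward scale $4R$. This gives
$$d\,\big\langle|\hat\psi-\hat\psi(\mathbf x)|^2\big\rangle_{Q_s(\mathbf x)}^{1/2}\le C_R\Big(\sum_{s'\le s}s'\beta(\mathbf x,s')+s\sum_{s\le s'\le4R}\beta(\mathbf x,s')+s\beta(0,1)\Big).$$
Now (6.2) yields (6.4). Since $\|\hat\psi\|_{L^2(Q_1)}\lesssim1$, the Kolmogorov–Riesz theorem gives compactness. By Lemma 6.1(a), the spatial gradient of the limit is constant. ∎

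By Lemma 6.1(a) and Arzelà–Ascoli, $\psi_j\to\mathbf a\cdot x+q(t)$ locally uniformly, with $q(0)=0$. Replace $x_0$ by $x_0-\mathbf a\cdot x$. This preserves $\delta$, $\beta$, Lebesgue measure and the form of (6.3). It distorts boxes and ellipticity constants only by bounded factors. So we may assume $\mathbf a=0$.

Let $S$ be the limit of $S_j$ from Lemma 2.1, and let $\mathcal A=\operatorname{div}S\nabla$. By (3.2), $u_j$ and $v_j$ converge locally uniformly, and their gradients converge weakly in $L^2_{loc}$. Lemma 2.1(b) identifies the limiting fluxes away from the limiting graph, which is a null set. Together with Lemma 6.1, this shows that the limits satisfy the hypotheses of Proposition 7.1 below.

## 7. Step 3: The limit is stationary

**Proposition 7.1.** *Let $\mathcal A=\operatorname{div}S(X)\nabla$ with $S$ symmetric and elliptic. Let $q$ be Lip(1/2) with $q(0)=0$, and let $\mu$ be the lift of Lebesgue measure to $\{x_0=q(t)\}$. Suppose that $u,v\approx(x_0-q(t))_+$ are continuous, have gradients in $L^2_{loc}$, and satisfy*
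$$(\partial_t-\mathcal A)u=(-\partial_t-\mathcal A)v=-\mu.$$
*Then $q=0$, and $u=v$ is independent of $t$.*

The equation for $u$ reads $\partial_tu-\mathcal Au+\partial_{x_0}\mathbf 1_{\{u>0\}}=0$. This is the link with the dam problem.

*Proof.* We first show that $q^h=q$ for each $h>0$. By scaling, take $h=1$. Put $w=u^1-u$ and $\rho=x_0-\min(q,q^1)$. By Lemma 3.2, $|w|\lesssim(1+\rho)^{-1}$ for $\rho>0$, while $w=0$ for $\rho\le0$.

*A contraction inequality.* Let $\mu_+$ and $\mu_-$ be the lifts of Lebesgue measure to the graphs of $\max(q,q^1)$ and $\min(q,q^1)$. We claim that
$$(\partial_t-\mathcal A)|w|\le\mu_+-\mu_-.\tag{7.1}$$
By Kato's inequality, the left side is a Radon measure bounded above by $|\mu-\mu^1|=\mathbf 1_{\{q\ne q^1\}}(\mu_++\mu_-)$. Near a point of the lower graph with $q\ne q^1$, the function $|w|$ coincides with $u$ or with $u^1$. So the left side equals $-\mu_-$ there. This proves (7.1).

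*A barrier.* Fix $r\ge1$. In $\{\rho>0,\ t<0\}$, consider bounded solutions $Y_1,Y_2$ with zero lateral data, defined as follows.

- $(-\partial_t-\mathcal A)Y_1=0$, and $Y_1=1-e^{-\rho/r}$ at $t=0$.
- $(-\partial_t-\mathcal A)Y_2=r^{-2}\mathbf 1_J(t)$, where $J=[-2r^2,-r^2]$, and $Y_2=0$ at $t=0$.

We claim that
$$Y_1\gtrsim\min(\rho/r,1)\quad\text{for }t\in J,\qquad Y_2\lesssim Y_1.\tag{7.2}$$

With $\delta=x_0-q$, the function $Y_1$ dominates the solution in $\{\delta>0\}$ with zero lateral data and final data $1-e^{-\delta/r}$. By Harnack's inequality and boundary comparison with $v\approx\delta$, that solution is at least $c\min(\delta/r,1)$ for $t\in J$. The same holds for $q^1$, using $v^1$. This gives the first claim.

For the second, let $Y_{2,s}$ be the part of $Y_2$ generated by the source in the layer $\{s<\rho\le2s\}$, where $s=r/2,r/4,\dots$. By the maximum principle, its supremum $m$ is approached in that layer. The boundary Hölder estimate on boxes of size $Ks$ gives $m\le CK^{-\gamma}m+C_Ks^2/r^2$. Hence $m\lesssim s^2/r^2$. By the first claim and the maximum principle, $Y_{2,s}\lesssim(s/r)Y_1$. The part generated in $\{\rho>r\}$ is at most 1, so it is likewise bounded by $CY_1$. Summing proves (7.2).

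Choose $c_0\in(0,\frac12)$ with $c_0Y_2\le Y_1$. For $-2r^2\le t\le0$, put
$$g(t)=1-c_0r^{-2}(-t-r^2)_+,\qquad\Phi=g-Y_1+c_0Y_2,$$
and let $\Phi=g$ where $\rho\le0$. Then $\Phi$ solves the adjoint equation in $\{\rho>0\}$, it equals $e^{-\rho/r}$ there at $t=0$, and $0\le\Phi\le g(t)$. Gaussian bounds give $\Phi\lesssim e^{-\rho/4r}$. Since $g(-2r^2)=1-c_0$, there is a structural constant $K$ such that
$$\Phi\le(1-c_0/2)\,e^{-\rho/Kr}\quad\text{at }t=-2r^2.\tag{7.3}$$

*Decay of mass.* Let $\eta\ge0$ be a bump function on $\mathbb R^{n-1}$, and let $\eta_L(x)=\eta(x/L)$. Apply (2.1) to $|w|$ and $\Phi$, with cutoffs tending to $\eta_L\mathbf 1_{[-2r^2,0]}$. The function $\Phi$ equals $g$ on the lower graph and is at most $g$ on the upper one. So (7.1) contributes a non-positive term. By local energy estimates and the decay of $\Phi$, the terms containing $\nabla\eta_L$ are $O_r(L^{n-2})$. Thus
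$$\int|w|\Phi\eta_L\,dX\Big|_{t=0}\le\int|w|\Phi\eta_L\,dX\Big|_{t=-2r^2}+O_r(L^{n-2}).$$
The same holds with any final time. Define
$$\mathcal M(r)=\sup_t\limsup_{L\to\infty}L^{1-n}\int|w(X,t)|\,e^{-\rho/r}\eta_L\,dX.$$
By (7.3), $\mathcal M(r)\le(1-c_0/2)\mathcal M(Kr)$. The pointwise bound on $w$ gives $\mathcal M(r)\lesssim\log(2+r)$. Iterating, we find $\mathcal M(1)=0$. But $|w|\gtrsim\rho$ between the two graphs, so $q^1=q$.

Hence $q=0$. Now $u^h-u$ and $v^h-v$ are bounded solutions in $D\times\mathbb R$ that vanish on the boundary. The boundary Hölder estimate at large scales shows that they are zero. Finally, $\mathcal A(u-v)=0$ in $\mathbb R^n$, and Lemma 3.3(b) gives $u=v$. ∎

Returning to the blow-up, we conclude that $\psi_j\to0$ and $u_j,v_j\to U(X)$ locally uniformly, with $U$ as in Lemma 3.3. Therefore $b_j(0,1)\to0$, and (6.1) gives $d_j\to0$.

## 8. Step 4: The linearized limit is trivial

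Fix $\chi_0\in C_c^\infty(-1,1)$ with $\chi_0\ge0$ and $\int\chi_0=1$. Put
$$\bar u(X)=\int u(X,t)\chi_0(t)\,dt,\qquad\hat u=\frac{u-\bar u}d,\qquad\hat v=\frac{v-\bar u}d.$$
By Lemma 6.1(a), $\Theta_u(\mathbf y,s)$ and $\Theta_v(\mathbf y,s)$ equal $1+o(d)$ for fixed $s$, locally uniformly in $\mathbf y$. So the bound on $\xi$ in (6.2), used at scales comparable to $R$ and to $s$, gives
$$\limsup_j\,\langle\!\langle|\hat u(X,t)-\hat v(X,t')|^2\rangle\!\rangle_{T_R}\lesssim R^{2+2\kappa},\tag{8.1}$$
$$\limsup_j\int_{T_R\cap\{|x_0|<s\}}|\hat u-\hat v|^2\le C_Rs^{3-2\kappa}.\tag{8.2}$$
For (8.2) we used the triangle inequality through two auxiliary times. By (8.1), $\hat u$ and $\hat v$ are bounded in $L^2_{loc}$.

### 8.1. Estimates in the boundary layer

**Lemma 8.1.** *Let $|h|\le R^2$, $f=\psi^h-\psi$ and $g=|f|+E^h$. For large $j$,*
$$\int_{T_R\cap\Omega}\delta^{-2}\Big(u^h-u-C\langle g\rangle_{Q_{C\delta}(\mathbf x)}\Big)_+^2\le C_Rd^2,$$
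*and the same holds for $v$.*

*Proof.* Let $w=u^h-u$. By Lemma 6.1(b), $w=u^h\le C_0g$ on $\Sigma$. Let $G$ be the Whitney extension of $C_0g$ to $\Omega$, built from means of $g$ over the projections of Whitney cubes. Then
$$0\le G\lesssim\langle g\rangle_{Q_{C\delta}(\mathbf x)},\qquad|\nabla G|+\delta|\partial_tG|\lesssim\delta^{-1}\langle|g-g(\mathbf x)|\rangle_{Q_{C\delta}(\mathbf x)}.$$
Therefore
$$\int_{T_{2R}\cap\Omega}|\nabla G|^2+\delta^2|\partial_tG|^2\lesssim\sum_{s\le CR}\frac1s\int_{Q_{CR}}\langle|g-g(\mathbf x)|^2\rangle_{Q_s(\mathbf x)}\,d\mathbf x\le C_Rd^2.$$
Indeed, by (6.4), $f$ contributes at most $C_Rd^2\sum s^{1-2\kappa}$. The squared increments of $E$ are bounded by the sum of the squared increments of the tent functions defining it. The tent function of $P$ contributes at most $C\ell(P)|P|$.

By (6.3), $(\partial_t-\mathcal A_j)w\le\operatorname{div}(F_u^h-F_u)$ in $\Omega$. The function $y=(w-G)_+$ is continuous and vanishes on $\Sigma$. Test the inequality for $w-G$ with $(y-\varepsilon)_+\zeta^2$, where $\zeta$ is a cutoff between $T_R$ and $T_{2R}$. Absorb the term containing $\partial_tG$ by Hardy's inequality, and let $\varepsilon\to0$. We obtain
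$$\int\frac{y^2\zeta^2}{\delta^2}\le C_R\int_{T_{2R}\cap\Omega}\big(w^2+|F_u|^2+|F_u^h|^2+|\nabla G|^2+\delta^2|\partial_tG|^2\big)\le C_Rd^2.\qquad∎$$

Outside $\Omega$, we have $u^h-u\lesssim g$. The negative part of $u^h-u$ is a time translate of $(u^{-h}-u)_+$. Since $\|g\|_{L^2(Q_{CR})}\le C_Rd$, it follows for $s<1$ that
$$\limsup_j\sup_{|h|\le R^2}\int_{T_R\cap\{|x_0|<s\}}|\hat u^h-\hat u|^2\le C_Rs.\tag{8.3}$$

### 8.2. The limiting problem

Consider a compact subset of $D\times\mathbb R$. For large $j$, (6.3) shows that both $(\partial_t-\mathcal A_j)\hat u$ and $(-\partial_t-\mathcal A_j)\hat v$ equal $-\int\hat u\chi_0'\,dt$ there, up to divergences of fields tending to zero in $L^2$. So Lemma 2.1(b) applies.

The function $\hat u$ is an average of its own time differences. Hence (8.2) and (8.3) exclude concentration at $x_0=0$. We conclude that
$$\hat u\to\dot u,\qquad\hat v\to\dot v\qquad\text{strongly in }L^2_{loc}(\mathbb R^{n+1}).$$
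The limits vanish for $x_0<0$, satisfy (8.1), and obey $\int\dot u\chi_0\,dt=0$. In $D\times\mathbb R$, time differences of $\dot u$ solve the forward equation, and time differences of $\dot v$ solve the backward equation. Put $\dot z=\dot u-\dot v$.

**Lemma 8.2.** *The limits have the following properties.*

*(a) For $\chi\in C_c^\infty(\mathbb R)$, the function $Z=\int\dot z\chi\,dt$ lies in $H^1_{loc}(\mathbb R^n)$, and $\mathcal AZ=-\int(\dot u+\dot v)\chi'\,dt$ in all of $\mathbb R^n$.*

*(b) In $D\times\mathbb R$,*
$$|\dot u^h-\dot u|+|\dot v^h-\dot v|\le C\langle|\dot\psi^h-\dot\psi|\rangle_{\{|t'-t|<Cx_0^2\}}+x_0k_h,$$
*where $k_h$ is bounded in $L^2(T_R)$, uniformly for $|h|\le R^2$.*

*(c) For each $h$ there is a function $m(\mathbf x)\approx1$ such that $w=\dot u^h-\dot u$ satisfies, for all $\zeta\in C_c^\infty(\mathbb R^{n+1})$,*
$$\int_{D\times\mathbb R}\big[-wU\zeta_t+(US\nabla w-wS\nabla U)\cdot\nabla\zeta\big]=-\int m\,(\dot\psi^h-\dot\psi)\,\zeta(0,\mathbf x)\,d\mathbf x.$$

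*Proof.* (a) Let $Z_j=\int(\hat u-\hat v)\chi\,dt$. Subtracting the equations in (6.3) gives
$$\mathcal A_jZ_j=-\int(\hat u+\hat v)\chi'\,dt+\operatorname{div}G_j+\lambda_j,\qquad\lambda_j(\phi)=\frac1d\int\phi\chi\,d(\mu_u-\mu_v),$$
with $G_j\to0$ in $L^2_{loc}$. In particular $\lambda_j\in H^{-1}_{loc}$. Let $y_j\in H^1_0(B_R)$ solve $\mathcal A_jy_j=\lambda_j$.

Given $|\mathbf g|\le1$, the solution $\phi\in H^1_0(B_R)$ of $\mathcal A_j\phi=\operatorname{div}\mathbf g$ is bounded in $C^\gamma$. By Lemma 6.1(a), $\int\mathbf g\cdot\nabla y_j=-\lambda_j(\phi)=o(1)$, uniformly in $\mathbf g$. So $y_j\to0$ in $W^{1,1}(B_R)$.

Thus $Z_j-y_j$ is bounded in $L^1$, and $\mathcal A_j(Z_j-y_j)$ converges in $H^{-1}(B_R)$. By interior estimates, $Z_j-y_j$ is bounded in $H^1_{loc}(B_R)$. Lemma 2.1(a) now gives (a).

(b) We have $g/d\to|\dot\psi^h-\dot\psi|$ in $L^2_{loc}$. Apply Fatou's lemma to Lemma 8.1, for both $h$ and $-h$.

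(c) Apply (2.1), with the matrix $S_j$, to $w_j=u^h-u$ and $v$. Since $u=v=0$ on $\Sigma$,
$$\int\big[-w_jv\zeta_t+(vS_j\nabla w_j-w_jS_j\nabla v)\cdot\nabla\zeta\big]=\int u^h\zeta\,d\mu_v-\int v\zeta\,d\mu_u^h+o(d).\tag{8.4}$$
The integrands on the right are uniformly Hölder continuous. By Lemma 6.1(a), we may replace the measures by lifts of Lebesgue measure, at a cost $o(d)$.

By Lemma 6.1(b), $u^h$ on the graph of $\psi$ is comparable to $f_-$, up to an error $O(E^h)$. Likewise, $v$ on the graph of $\psi^h$ is comparable to $f_+$, up to an error $O(E)$. So the right side of (8.4) is $-\int m_jf\,\zeta(0,\mathbf x)\,d\mathbf x+o(d)$, with $m_j\approx1$. Let $m$ be a weak-$*$ limit of $m_j$, and recall that $f/d$ converges strongly.

Divide the left side of (8.4) by $d$. On $\{x_0>s\}$ it converges to the expected limit, by Lemma 2.1(b). It remains to estimate the layer $\{|x_0|<s\}$.

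There, (8.3) and (3.2) give $\int|w_j|(v+|\nabla v|)\le C_Rs^{1/2}d$. Next, $v\lesssim\rho+|f|+E$, where $\rho=\min(\delta,\delta^h)_+$. Caccioppoli's inequality on Whitney cubes of $\{\rho>0\}$ gives $\|\rho\nabla w_j\|_{L^2(T_R)}\le C_Rd$. Also $\|\nabla w_j\|_{L^2(T_R)}\le C_R$, and $|f|+E$ has $L^2$ norm at most $C_Rs^{1/2}d$ on the layer. Hence $\int v|\nabla w_j|\le C_Rs^{1/2}d$ on the layer. Let $j\to\infty$, and then $s\to0$. ∎

### 8.3. A Liouville theorem

**Lemma 8.3.** *The functions $\dot u$ and $\dot v$ are polynomials in $t$.*

*Proof.* Fix $\chi\in C_c^\infty(\mathbb R)$, and let $\tilde u,\tilde v$ be the time convolutions of $\dot u,\dot v$ with $\chi*\chi$. For $k\ge1$, put
$$y_+=\partial_t^k\tilde u,\qquad y_-=\partial_t^k\tilde v,\qquad\sigma=y_++y_-,\qquad Z=\partial_t^{k-1}(\tilde u-\tilde v).$$
Then $(\pm\partial_t-\mathcal A)y_\pm=0$ in $D\times\mathbb R$, and $Z_t=y_+-y_-$. Using also Lemma 8.2(a), we have
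$$\mathcal AZ=\sigma\ \text{ in }\mathbb R^n,\qquad\mathcal A\sigma=Z_{tt}\ \text{ in }D.\tag{8.5}$$

We first check the behavior at $\partial D$. Write $y_+=\dot u*\chi'*\chi^{(k-1)}$, and note that $\dot u*\chi'$ is an integral of time differences of $\dot u$. After the second convolution, the first term in Lemma 8.2(b) is locally bounded. So $(|y_\pm|-C_R)_+/x_0\in L^2(T_R)$ for a suitable $C_R$. By Caccioppoli's inequality on Whitney cubes, $(|y_\pm|-C_R)_+$ is then a subsolution of finite energy with zero trace. Hence $y_\pm$ is locally bounded up to $\partial D$. Lemma 3.3(a) now gives $|Z|\le Cx_0^{1+\gamma/2}$ locally.

Let $\zeta$ be a cutoff between $T_R$ and $T_{2R}$, and let $\eta_s(x_0)$ cut off the layer $\{x_0<s\}$. Test the two equations in (8.5) with $\sigma\zeta\eta_s$ and $Z\zeta\eta_s$, respectively, and subtract. Since $S$ is symmetric, the terms $S\nabla Z\cdot\nabla\sigma$ cancel.

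On the support of $\nabla\eta_s$, the $L^2$ means of $\nabla Z$ and $\nabla\sigma$ are $O(s^{\gamma/2})$ and $O(s^{-1})$. So the terms containing $\nabla\eta_s$ are $O(s^{\gamma/2})$. Letting $s\to0$, we get
$$\int(\sigma^2+Z_t^2)\zeta\lesssim\int_{T_{2R}\cap\{x_0>0\}}\Big(R^{-2}|Z||Z_t|+R^{-1}|\sigma||\nabla Z|+R^{-1}|Z||\nabla\sigma|\Big).$$
Put $N_k(R)=\|\partial_t^k\tilde u\|_{L^2(T_R)}+\|\partial_t^k\tilde v\|_{L^2(T_R)}$. On $T_{2R}\cap\{x_0>0\}$, the inequalities of Hardy and Caccioppoli give
$$\|Z/x_0\|_2^2\lesssim\|\nabla Z\|_2^2\lesssim R^{-2}N_{k-1}(4R)^2+N_{k-1}(4R)N_k(4R),\qquad\|x_0\nabla\sigma\|_2\lesssim N_k(4R).$$
By Young's inequality, for every $\varepsilon>0$,
$$N_k(R)\le\varepsilon N_k(4R)+C_\varepsilon R^{-2}N_{k-1}(4R).$$
By (8.1), every $N_k$ is $O(R^{m_0})$, with $m_0$ independent of $k$ and $\chi$. Iterating the last inequality with small $\varepsilon$ shows that $N_{k-1}=O(R^{m_1})$ implies $N_k=O(R^{m_1-2})$. Since $N_k$ is nondecreasing, it vanishes once $2k>m_0$. As $\chi$ was arbitrary, the lemma follows. ∎

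*Completion of the proof of Proposition 5.2.* By Lemma 8.3, (8.1) and the equivalence of norms on polynomials,
$$\sup_{|t|\le R^2}\langle|\partial_t^i\dot u(\cdot,t)|^2\rangle_{B_R}^{1/2}\le CR^{1+\kappa-2i}\qquad(i\ge1),$$
and likewise for $\dot v$.

Fix $h$ and let $w=\dot u^h-\dot u$. At a fixed time, the $L^2$ means of $w$ and $w_t$ over $B_R$ are $O(R^{\kappa-1})$ and $O(R^{\kappa-3})$. Since $\mathcal Aw=w_t$ in $D$, the $L^2$ mean of $x_0\nabla w$ is also $O(R^{\kappa-1})$. Use Lemma 8.2(c) with $\zeta=\chi(t)\eta(X/R)$, where $\chi$ is arbitrary and $\eta$ is a bump function. For almost every $t$ we obtain
$$R^{n-1}|\dot\psi(t+h)-\dot\psi(t)|\lesssim\int_{B_R\cap D}\Big(U|w_t|+\frac{U|\nabla w|+|w||\nabla U|}R\Big)=O(R^{n-2+\kappa}).$$
Letting $R\to\infty$, we see that $\dot\psi$ is constant. By Lemma 6.3, $\beta(0,1)=o(d)$.

Lemma 8.2(b) now shows that $w$ has locally finite energy and zero trace. Moser's estimate gives $\sup_{T_R}|w|=O(R^{\kappa-1})$, so $w=0$. Thus $\dot u$ is independent of $t$, and the same argument applies to $\dot v$.

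By Lemma 8.2(a), $\mathcal A\dot z=0$ in $\mathbb R^n$. By (8.1) and local boundedness, $\sup_{B_R}|\dot z|=O(R^{1+\kappa})$. Lemma 3.3(b) gives $\dot z=0$.

Hence $\dot u(X,t)=\dot v(X,t')$ for all $t,t'$, and strong convergence gives $\xi(0,1)=o(d)$. So $b(0,1)=o(d)$, which contradicts (6.1). This proves Proposition 5.2, and with it Theorem 1.1. ∎

## 9. Proof of Theorem 1.2

Let $v^\pm$ be the adjoint solutions from Lemma 3.1 for the domains $\{\pm\delta>0\}$. Let $\nu^\pm\in A_\infty$, $\mu^\pm$ and $\Theta^\pm$ be the associated objects. With $z=v^+/\Theta^+(\mathbf x,r)-v^-/\Theta^-(\mathbf x,r)$, redefine
$$\xi(\mathbf x,r)=r^{-1}\langle\!\langle|z(Y,s)-z(Y,s')|\rangle\!\rangle_{T(\mathbf x,r)},\qquad b=\beta+\xi,\qquad e=\epsilon_{\nu^+}+\epsilon_{\nu^-}+\epsilon_\psi.$$
By Step 1, it suffices to prove Proposition 5.2 for these quantities. Set up the blow-up as in Step 2, without the shear. Lemmas 6.1 and 6.3 hold with the same proofs, with $\pm\delta$ in the bounds for $v^\pm$.

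Now $z=v^+-v^-$ satisfies $\mathcal L^*z=\mu^--\mu^+$. Fix a large $R$ and a cutoff $\zeta\in C_c^\infty(T_{2R})$ equal to one on $T_R$. Let $y$ solve $\mathcal L^*y=\zeta(\mu^--\mu^+)$ in $T_{2R}$, with zero lateral and final data. It differs from $\zeta z$ by the energy solution of a problem with right side in $L^2+\operatorname{div}L^2$.

For $|\mathbf g|\le1$, the solution $\phi$ of $\mathcal L\phi=\operatorname{div}\mathbf g$ with zero lateral and initial data is bounded in $C^\gamma$. By duality and Lemma 6.1(a),
$$\Big|\int\mathbf g\cdot\nabla y\Big|=\Big|\int\phi\zeta\,d(\mu^--\mu^+)\Big|=o(d).$$
Hence $\|\nabla y\|_{L^1}=o(d)$. Integrating along vertical lines gives
$$\int_{Q_{2R}}\sup_{x_0}|y|\,d\mathbf x=o(d).$$

The function $z-y$ is an adjoint solution in $T_R$. By (6.2), its mean time oscillation there is at most $CR^{1+\kappa}d+o(d)$. Lemma 3.2 gives
$$|\partial_t(z-y)|\le CR^{\kappa-1}d+o(d)\quad\text{in }T_{R/4}.$$
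Since $R$ is arbitrary and $z=0$ on $\Sigma$, we conclude that
$$\xi(0,1)=o(d),\qquad\|z^h\circ\Psi\|_{L^1(Q_1)}=o(d)\quad\text{for }|h|\le2.$$
By Lemma 6.1(b), $|z^h\circ\Psi|\ge c(|\psi^h-\psi|-E^h)$. So the function $\dot\psi$ of Lemma 6.3 is constant on $(-1,1)$, and $\beta(0,1)=o(d)$. This contradicts (6.1). ∎
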